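# Sharp Riesz-type interpolation in the Cuntz semigroup of an arbitrary C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a_0,a_1\precsim b_0,b_1$ be positive elements over a C\*-algebra $A$. We prove that for every $n\ge1$ and $\varepsilon>0$ there is a Cuntz class $z$ with $n[(a_i-\varepsilon)_+]\le z\le n[b_0],\ (n+1)[b_1]$. No hypothesis on $A$ is needed. The constant $n+1$ is optimal for every $n$, even for nuclear, stably finite algebras of real rank zero. This strengthens the interpolation theorem of Pasnicu and Perera for algebras with the ideal property. We also prove a version without $\varepsilon$, and show that $W(A)$ is always hereditary in $\mathrm{Cu}(A)$. Finally, we disprove the Blackadar–Handelman density conjecture with a simple AH algebra that has a unique trace.

## 1. Introduction

Let $W(A)$ be the Cuntz semigroup of $A$, and let $[a]$ denote the class of $a\in M_\infty(A)_+$. Since $\mathrm{Cu}(A)=W(A\otimes\mathcal K)$, our interpolation results also hold in $\mathrm{Cu}(A)$. For unital $A$, let $DF(A)$ be the compact convex set of normalized dimension functions, that is, of states on $(W(A),[1])$. Let $LDF(A)$ be the subset of lower semicontinuous ones.

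### Known results

Pasnicu and Perera [PP, Theorem 2.2] proved the following. If $A$ has the ideal property (every closed ideal is generated by its projections), $a_0,a_1\precsim b_0,b_1$ and $\varepsilon>0$, then there are a projection $p$ and an integer $M$ with
$$[(a_i-\varepsilon)_+]\le[p]\le M[b_j]\qquad(i,j=0,1).$$
There is no control on $M$. The other results on interpolation fall into three groups.

* **Special classes.** True Riesz interpolation, $[a_i]\le z\le[b_j]$, holds for purely infinite algebras [PP] and for simple $\mathcal Z$-stable algebras (Tikuisis [T, Proposition 5.4]). It also holds for algebras of stable rank one (Antoine, Perera, Robert and Thiel [APRT2], extending Perera [Pe]).
* **All algebras, with a factor 2.** Trivially $[a_i]\le[a_0]+[a_1]\le2[b_j]$. Property (O7) of [APRT1] gives $[(a_i-\varepsilon)_+]\le z\le[b_0],\,2[b_1]$.
* **All algebras, after passing to functionals.** Robert [Rob] established Riesz properties for the realification of $\mathrm{Cu}(A)$. Two preprints of November 2026 [S1, S2] prove the Blackadar–Handelman conjecture that $DF(A)$ is a Choquet simplex. Such results yield inequalities in the semigroup only after multiplication by an unspecified integer.

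### New results

**Theorem A.** *Let $A$ be any C\*-algebra and let $k,l\ge1$. Suppose that $a_0,\dots,a_k,b_0,\dots,b_l\in M_\infty(A)_+$ satisfy $a_i\precsim b_j$ for all $i,j$.*

1. *For every $n\ge1$ and $\varepsilon>0$ there is $z\in W(A)$ with*
$$n[(a_i-\varepsilon)_+]\le z\le(n+jk)[b_j]\quad\text{for all }i,j.$$
2. *For all $m,n\ge1$ there is $z\in W(A)$ with*
$$mn[a_i]\le z\le(m+1)(n+jk)[b_j]\quad\text{for all }i,j.$$
3. *If $A$ has the ideal property, then $z$ in (1) can be chosen so that $z\le[p]\le Mz$ for some projection $p$ and some integer $M$. If $A$ has real rank zero, then $z$ in (1) can be chosen to be the class of a projection.*

For $k=l=1$, part (1) is the statement in the abstract, and part (2) gives $n^2[a_i]\le z\le(n+1)^2[b_j]$. Thus the universal factor $2$ is replaced by explicit factors tending to $1$.

The case $n=k=l=1$ of part (3) contains the theorem of Pasnicu and Perera. Part (2) implies the simplex theorem of [S1, S2]; see Corollary 6.1.

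Universal constants are impossible if one insists on projections as interpolants. Indeed, the Jiang–Su algebra has the ideal property and has nonzero positive elements of arbitrarily small rank, while every nonzero projection over it has trace at least $1$.

For two upper bounds, the constants in part (1) are optimal.

**Theorem B.**

1. *Let $k\ge1$. There are $a_0,\dots,a_k\precsim b_0,b_1$ over $C(\mathbb{CP}^k)$ and $\varepsilon>0$ with the following property. For every $n\ge1$, if $n[(a_i-\varepsilon)_+]\le z\le n[b_0],\,N[b_1]$ for all $i$, then $N\ge n+k$.*
2. *There is a separable, unital, nuclear, stably finite C\*-algebra of real rank zero, containing projections $a_0,a_1\precsim b_0,b_1$, such that for no $n\ge1$ is there a $z$ with $n[a_i]\le z\le n[b_j]$ for all $i,j$.*

We do not claim optimality in Theorem A(2), or when $l\ge2$.

The $\varepsilon$ is removed by means of the following result.

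**Theorem C.** *Let $a,b\in A_+$ with $a\precsim b$, and let $m\ge1$. There is an $(m+1)\times m$ matrix $r$ with entries in $\overline{bA}$ such that $r^*r=a\otimes1_m$. Consequently, $W(A)$ is hereditary in $\mathrm{Cu}(A)$ for every C\*-algebra $A$.*

Heredity was known, for example, for stable rank one [ABP] and for finite radius of comparison [BRTTW]. Remark 2.9 of the arXiv version of [ABP] refers to non-hereditary examples. By Theorem C, no such example exists.

Removing $\varepsilon$ matters because dimension functions need not be lower semicontinuous. Blackadar and Handelman [BH] also conjectured that $LDF(A)$ is dense in $DF(A)$. This is known for commutative algebras [BH]. It is also known when $A$ has finite radius of comparison or $W(A)$ is almost unperforated (De Silva [dS], extending [BPT]). To my knowledge the general case has remained open. It fails, even for AH algebras with the ideal property.

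**Theorem D.** *There is a simple, separable, unital AH algebra $A$ with a unique tracial state $\tau$, together with $a\in A_+$ and $d\in DF(A)$, such that*
$$LDF(A)=\{d_\tau\},\qquad d_\tau(a)\le\tfrac12,\qquad d(a)=1.$$
*In particular, $LDF(A)$ is not dense in $DF(A)$.*

## 2. Preliminaries

Let $\tilde A$ be the unitization of $A$. For a rectangular matrix $w$ over $A$, put $[w]=[w^*w]=[ww^*]$. This agrees with the previous notation when $w$ is positive. We use the following standard facts.

* **(C1)** $[swt]\le[w]$ for matrices $s,t$ over $\tilde A$.
* **(C2)** If $w_\nu\to w$ and $[w_\nu]\le x$ for all $\nu$, then $[w]\le x$.
* **(C3)** If $a,b\in A_+$, $a\precsim b$ and $\varepsilon>0$, then $(a-\varepsilon)_+=r^*r$ for some $r\in\overline{bA}$. Also $(a-\varepsilon)_+\precsim(b-\delta)_+$ for some $\delta>0$. See [R2, Proposition 2.4].
* **(C4)** If $w$ has $N$ rows and its entries lie in $\overline{bA}$, then $[w]\le N[b]$.

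Fact (C4) follows from (C1) and (C2), since $w=\lim_\nu(b^{1/\nu}\otimes1_N)w$. For projections, Cuntz subequivalence is Murray–von Neumann subequivalence. Since $W(M_N(A))=W(A)$, we may assume that any finitely many given matrices lie in $A$.

In Section 6 we also use a lemma of Blackadar and Rørdam [BR, Lemma 2.8].

* **(C5)** Let $A$ be unital and $x,y\in W(A)$. If $d(x)<d(y)$ for all $d\in DF(A)$, then $Nx+[1]+t\le Ny+t$ for some $N\ge1$ and $t\in W(A)$.

## 3. The interpolant

For $k=l=1$ the idea is simple. Represent the two lower bounds by elements $u,v\in\overline{b_1Ab_0}$, and form the classical Kronecker pencil of size $(n+1)\times n$:
$$w=\begin{pmatrix}u&&\\ v&\ddots&\\ &\ddots&u\\ &&v\end{pmatrix}.$$
Its size gives $[w]\le n[b_0],\,(n+1)[b_1]$. Deleting the last row leaves a triangular matrix with diagonal $u$, and deleting the first row leaves one with diagonal $v$. A triangular matrix dominates its diagonal, so $n[u],n[v]\le[w]$.

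In general we use the Sylvester matrix of multiplication by a polynomial. Let $P=\sum_{\nu=0}^eP_\nu t^\nu\in A[t]$ have formal degree $e$, where $t$ is a central variable. Define the $(n+e)\times n$ matrix
$$T_n(P)=(P_{\alpha-\beta})_{0\le\alpha<n+e,\ 0\le\beta<n},$$
with $P_\nu=0$ for $\nu\notin\{0,\dots,e\}$. This is the matrix, in the monomial bases, of left multiplication by $P$ between the free right $\tilde A$-modules of polynomials of degree $<n$ and of degree $<n+e$. Hence
$$T_n(QP)=T_{n+e}(Q)\,T_n(P).\tag{3.1}$$

**Lemma 3.1.** *For every $\lambda\in\mathbb C$ we have $n[P(\lambda)]\le[T_n(P)]$.*

*Proof.* Replace both monomial bases by the bases of powers of $t-\lambda$. This multiplies $T_n(P)$ on each side by an invertible scalar matrix. The resulting matrix has the same form as $T_n(P)$, with the Taylor coefficients of $P$ at $\lambda$ in place of the $P_\nu$. Its first $n$ rows therefore form a lower triangular matrix $L$ with every diagonal entry equal to $P(\lambda)$. By (C1), $[L]\le[T_n(P)]$.

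For $s>0$ let $D_s=\operatorname{diag}(s,s^2,\dots,s^n)$. The $(\alpha,\beta)$ entry of $D_sLD_s^{-1}$ is $s^{\alpha-\beta}L_{\alpha\beta}$. Hence $D_sLD_s^{-1}\to P(\lambda)\otimes1_n$ as $s\to0$. By (C1) and (C2), $n[P(\lambda)]\le[L]$. ∎

**Proposition 3.2.** *Let $a_0,\dots,a_k,b_0,\dots,b_l\in A_+$, where $k,l\ge1$. Suppose there are $r_{ij}\in\overline{b_jA}$ with $r_{ij}^*r_{ij}=a_i$ for all $i,j$. Then for every $n\ge1$ there is $z\in W(A)$ with $n[a_i]\le z\le(n+jk)[b_j]$ for all $i,j$.*

*Proof.* Let $\ell_0,\dots,\ell_k\in\mathbb C[t]$ be the Lagrange polynomials of degree $k$ for the nodes $0,\dots,k$. For $1\le j\le l$ put
$$Q_j(t)=\sum_{i=0}^k\ell_i(t)\,r_{ij}\,r_{i,j-1}^*.$$
Let $P=Q_l\cdots Q_1$ and $z=[T_n(P)]$.

*Upper bounds.* By (3.1),
$$T_n(P)=T_{n+(l-1)k}(Q_l)\cdots T_{n+k}(Q_2)\,T_n(Q_1).$$
The factor belonging to $Q_j$ has $n+jk$ rows, and its entries lie in $\overline{b_jA}$. By (C1) and (C4), $z\le(n+jk)[b_j]$ for $j\ge1$. The matrix $T_n(Q_1)^*$ has $n$ rows, and its entries lie in $\overline{b_0A}$. So $z\le n[b_0]$ as well.

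*Lower bounds.* We have $Q_j(i)=r_{ij}r_{i,j-1}^*$, and therefore
$$r_{il}^*\,P(i)\,r_{i0}=a_i^{\,l+1}.$$
Thus $[a_i]\le[P(i)]$. Lemma 3.1 gives $n[a_i]\le z$. ∎

**Proof of Theorem A(1).** Assume that all the elements lie in $A$. By (C3), Proposition 3.2 applies to the elements $(a_i-\varepsilon)_+$ and $b_j$. ∎

**Proof of Theorem A(3).** Let $[c]$, with $c\ge0$, be an interpolant given by part (1) for $\varepsilon/2$. By (C3) there is $\delta>0$ with $n[(a_i-\varepsilon)_+]\le[(c-\delta)_+]$ for all $i$. So every $z$ with
$$[(c-\delta)_+]\le z\le[c]\tag{3.2}$$
satisfies part (1). Real rank zero and the ideal property both pass to matrix algebras, so we may assume $c\in A$.

Suppose $A$ has real rank zero. Choose a projection $p\in\overline{cAc}$ with $\|pcp-c\|<\delta$. Then $(c-\delta)_+\precsim pcp\precsim p\precsim c$, so $z=[p]$ satisfies (3.2).

Suppose $A$ has the ideal property. By [PP, Lemma 2.3] there are a projection $q$ and $N\ge1$ with $[(c-\delta)_+]\le[q]\le N[c]$. We may assume $q\in A$. By (C3) there are $r_1,\dots,r_N\in\overline{cA}$ with $q=\sum_\nu r_\nu^*r_\nu$. Put $e=\sum_\nu r_\nu r_\nu^*\in\overline{cAc}$.

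Each $[r_\nu]$ lies below both $[q]$ and $[e]$. Hence $[e]\le N[q]$ and $[q]\le N[e]$. The class $z=[(c-\delta)_++e]$ satisfies (3.2), and
$$z\le(N+1)[q]\le N(N+1)z.$$
Take $p=q\otimes1_{N+1}$. ∎

## 4. Removing the $\varepsilon$

The proof of Theorem C combines a Baire category argument with the fact that nilpotents are limits of invertibles. The latter device is familiar from [R1] and [BRTTW].

**Proof of Theorem C.** For integers $s\ge1$ put $a_s=(a-1/s)_+$. By (C3), choose $r_s\in\overline{bA}$ with $r_s^*r_s=a_s$. Let $B=\overline{bAb}$.

Choose a continuous real function $f_s$ with $f_s(0)=0$ and $f_s(t)\,(t-\frac1{s+1})=1$ for $t\ge1/s$. Then $a_s\,(1-f_s(a)a_{s+1})^2=0$, so $r_s=r_sf_s(a)a_{s+1}$. That is,
$$r_s=c_s\,r_{s+1},\qquad\text{where }c_s=r_sf_s(a)r_{s+1}^*\in B.$$

Let $E$ be the Banach space of $(m+1)\times m$ matrices over $\overline{bA}$. Let $G$ be the group of invertible elements of $M_{m+1}(B+\mathbb C1)$. It acts on $E$ by left multiplication, and each element of $G$ acts as a homeomorphism. Put
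$$R_s=\begin{pmatrix}r_s\otimes1_m\\0\end{pmatrix}\in E,\qquad C_s=\operatorname{diag}(c_s,\dots,c_s,0)\in M_{m+1}(B).$$
Then $R_s=C_sR_{s+1}$.

*Step 1: the orbit closures increase.* Let $U$ be the permutation matrix of an $(m+1)$-cycle. Then $UC_s$ is a weighted cyclic shift with one weight equal to zero, so $(UC_s)^{m+1}=0$. Therefore
$$C_s+\delta U^{-1}=U^{-1}(UC_s+\delta)\in G\quad\text{for all }\delta\ne0.$$
Letting $\delta\to0$ gives $R_s\in\overline{GR_{s+1}}$. Hence $\overline{GR_s}\subseteq\overline{GR_{s+1}}$.

Let $Y\subseteq E$ be the closure of $\bigcup_sGR_s$. It is a nonempty complete metric space. By the inclusions just proved, $\bigcup_{s>N}GR_s$ is dense in $Y$ for every $N$.

*Step 2: Baire's theorem.* The set
$$V_N=\{R\in Y:\ \|a\otimes1_m-SR\|<1/N\text{ for some }S\in M_{m,m+1}(A)\}$$
is open in $Y$. It contains $gR_s$ whenever $g\in G$ and $s>N$, because $S=R_s^*g^{-1}$ gives $SgR_s=a_s\otimes1_m$. So $V_N$ is dense in $Y$. By Baire's theorem there is $R\in\bigcap_NV_N$.

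*Step 3: polar decomposition.* Every product $SR$ lies in the closed left ideal $\overline{M_m(A)|R|}$, because $R=\lim_\nu R|R|^{1/\nu}$. Hence $a\otimes1_m$ lies in this left ideal. Taking adjoints and square roots gives
$$h:=a^{1/2}\otimes1_m\in\overline{|R|M_m(A)}.$$
Let $R=v|R|$ be the polar decomposition over $A^{**}$, and put $r=vh$. Then $r\in\overline{RM_m(A)}\subseteq E$. Also $v^*vh=h$, so $r^*r=h^2=a\otimes1_m$.

*Heredity.* Suppose $a\in(A\otimes\mathcal K)_+$ and $a\precsim b$ with $b\in M_N(A)_+$. Apply the first part in $A\otimes\mathcal K$ with $m=1$. Then $a$ is Cuntz equivalent to
$$rr^*\in M_2\big(\overline{b(A\otimes\mathcal K)b}\big)\subseteq M_{2N}(A).$$
So $[a]\in W(A)$. ∎

**Proof of Theorem A(2).** Assume that all the elements lie in $A$. Apply Theorem C to each relation $a_i\precsim b_j$, and append a zero column to the resulting matrix. This gives the hypothesis of Proposition 3.2 in $M_{m+1}(A)$ for the elements $(a_i\otimes1_m)\oplus0$ and $b_j\otimes1_{m+1}$. Their classes are $m[a_i]$ and $(m+1)[b_j]$. ∎

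## 5. Optimality

**Proof of Theorem B(1).** Let $q\in M_{k+1}(C(\mathbb{CP}^k))$ be the projection onto the tautological line bundle $\lambda$. Put $b_0=1$ and $b_1=q$, and let $a_0,\dots,a_k$ be the diagonal entries of $q$. Then $a_i\precsim b_0,b_1$ and $\sum_ia_i=1$. Fix $0<\varepsilon<1/(k+1)$. At every point, some $(a_i-\varepsilon)_+$ is nonzero.

Suppose $z=[c]$, with $c\ge0$, satisfies the inequalities in the statement. Then $c$ has rank exactly $n$ at every point. By compactness, its nonzero eigenvalues are bounded away from zero, so $c$ is Cuntz equivalent to a projection of rank $n$. Since $z\le n[1]$, this projection is trivial.

Now $z\le N[q]$ gives $\lambda^{\oplus N}\cong\underline{\mathbb C}^n\oplus\eta$ for a bundle $\eta$ of rank $N-n$. Its total Chern class is $(1+h)^N$ in $H^*(\mathbb{CP}^k)=\mathbb Z[h]/(h^{k+1})$, where $h=c_1(\lambda)$. Hence $\min(N,k)\le N-n$. Since $n\ge1$, this forces $N\ge n+k$. ∎

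The failure of Riesz properties in real rank zero was observed, at the level of $K_0$, by Goodearl [G]. The next example uses a Fredholm index, which gives an obstruction for every $n$ at once.

**Proof of Theorem B(2).**

*The algebra.* Let $H=\ell^2(\mathbb Z)=H_-\oplus H_+$, where $H_+$ is spanned by the basis vectors $\delta_\nu$ with $\nu\ge0$. Fix an irrational $\theta$. Let $C$ be the rotation algebra generated by $U\delta_\nu=\delta_{\nu+1}$ and $V\delta_\nu=e^{2\pi i\theta\nu}\delta_\nu$. It is simple, unital, nuclear and stably finite, and it has real rank zero [EE]. In particular $C\cap\mathcal K(H)=0$.

Let $B$ consist of the operators in $C+\mathcal K(H)$ that leave both $H_-$ and $H_+$ invariant. Let $e_-$ and $e_+$ be the rank-one projections onto $\mathbb C\delta_{-1}$ and $\mathbb C\delta_0$. Then $V$ and $w=U(1-e_-)$ lie in $B$, and
$$w^*w=1-e_-,\qquad ww^*=1-e_+.$$
So $B$ is an extension of $C$ by $\mathcal K(H_-)\oplus\mathcal K(H_+)$.

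The algebra $B$ is stably finite. Indeed, an isometry in $M_N(B)$ is a compact perturbation of an isometry in $M_N(C)$, and the latter is unitary. The original isometry therefore has index zero, so it is unitary.

Put
$$A=\{(S,T)\in B\oplus B:\ S-T\in\mathcal K(H)\}.$$
This algebra is separable, unital and stably finite. It is an extension of $C$ by $\mathcal K^{\oplus4}$, so it is nuclear. An extension of real rank zero algebras has real rank zero when the ideal has trivial $K_1$ [BP, §3]. Hence $A$ has real rank zero.

*The projections.* Put
$$b_0=(1-e_-,\,1),\qquad b_1=(1-e_+,\,1),$$
$$a_0=(1-e_-,\,1-e_-),\qquad a_1=(1-e_--e_+,\,1).$$
Clearly $a_1\le b_0,b_1$ and $a_0\le b_0$. The partial isometry $(w,w)$ shows that $a_0\precsim b_1$.

*No interpolant exists.* Suppose $n[a_i]\le z\le n[b_j]$ for all $i,j$. As in the proof of Theorem A(3), real rank zero lets us assume that $z=[p]$ for a projection $p$. Choose projections $p_j\le b_j\otimes1_n$ that are Murray–von Neumann equivalent to $p$.

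The first coordinates of $a_0,b_0,b_1$ are equivalent in $B$, and the second coordinates of $a_1,b_0,b_1$ are equal. So in each coordinate, $b_j\otimes1_n$ is subequivalent to its subprojection $p_j$. Since $B$ is stably finite, $p_j=b_j\otimes1_n$.

Hence there is a partial isometry $(S,T)\in M_n(A)$ from $b_0\otimes1_n$ to $b_1\otimes1_n$. On $H_+^n$, the operator $T$ is unitary, whereas $S$ is an isometry with $n$-dimensional cokernel. Their Fredholm indices are $0$ and $-n$. This is impossible, because $S-T$ is compact. ∎

## 6. Dimension functions

We first show that Theorem A contains the simplex theorem.

**Corollary 6.1** (first proved in [S1, S2]). *If $A$ is unital and $K=DF(A)$ is nonempty, then $K$ is a Choquet simplex.*

*Proof.* It suffices to show that $\operatorname{Aff}(K)$ has interpolation for strict pointwise inequalities [Alf, §II.3]. Let $f_0,f_1<g_0,g_1$ in $\operatorname{Aff}(K)$.

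For $x\in W(A)$ write $\hat x(d)=d(x)$. These functions separate points and include the constant $1$, so their rational span is dense in $\operatorname{Aff}(K)$. We can therefore find $x_i,y_j,y\in W(A)$ and an integer $q\ge1$ with
$$f_i<(\hat x_i-\hat y)/q<(\hat y_j-\hat y)/q<g_j\quad\text{for all }i,j.$$
By (C5) there are $N$ and $t$ with $Nx_i+t\le Ny_j+t$. Taking a common multiple of the four integers and a sum of multiples of the four elements $t$, we may use the same $N$ and $t$ for all $i,j$.

Theorem A(2) gives $z_n$ with $n^2(Nx_i+t)\le z_n\le(n+1)^2(Ny_j+t)$. Put
$$h_n=\frac1q\left(\frac{n^{-2}\hat z_n-\hat t}{N}-\hat y\right).$$
Then $(\hat x_i-\hat y)/q\le h_n\le(\hat y_j-\hat y)/q+O(1/n)$ uniformly on $K$. So $f_i<h_n<g_j$ for large $n$. ∎

The next construction uses Villadsen's method of twisted point evaluations and Chern class obstructions [V].

**Proof of Theorem D.**

*Step 1: the algebra.* Put $R_0=1$, and for $s\ge1$ put
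$$m_s=2^{s+1}-1,\qquad R_s=(m_s+1)R_{s-1},\qquad N_s=sR_s,\qquad Y_s=(\mathbb{CP}^{N_s})^{m_s}.$$
Let $X_0$ be a point and $X_s=X_{s-1}\times Y_s$. We omit pullbacks along coordinate projections from the notation. Let $\lambda_{s,1},\dots,\lambda_{s,m_s}$ be the tautological line bundles of the factors of $Y_s$. Put $h_{s,\nu}=c_1(\lambda_{s,\nu})$ and $\zeta_s=\bigoplus_\nu\lambda_{s,\nu}$.

Choose a sequence in $\prod_sY_s$ all of whose tails are dense, and let $x_t\in X_t$ be the projection of its $t$-th term. Then for each $s$, the images in $X_s$ of the points $x_t$, $t\ge s$, are dense.

Define bundles $\xi_s$ of rank $R_s$ over $X_s$ by
$$\xi_0=\mathbb C,\qquad \xi_s=\xi_{s-1}\oplus\big(\xi_{s-1}|_{x_{s-1}}\otimes\zeta_s\big).$$
Let $A_s$ be the C\*-algebra of continuous endomorphisms of $\xi_s$. Define unital embeddings $\phi_s:A_{s-1}\to A_s$ by
$$\phi_s(f)=f\oplus\big(f(x_{s-1})\otimes1_{\zeta_s}\big).$$
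Let $A$ be the inductive limit. It is a separable unital AH algebra.

If $0\ne f\in A_s$, then for some $t\ge s$ the image of $f$ in $A_t$ is nonzero at $x_t$. Its image in $A_{t+1}$ is then nonzero at every point, and hence full. So $A$ is simple.

Every tracial state on $A_s$ is an average of the normalized fibre traces. For self-adjoint $f$, applying $\phi_s$ divides the oscillation of $x\mapsto\operatorname{tr}f(x)$ by $m_s+1$. So $A$ has a unique tracial state $\tau$. Lower semicontinuous dimension functions correspond to quasitraces [BH], and quasitraces on a unital exact algebra are traces [H]. Hence $LDF(A)=\{d_\tau\}$.

*Step 2: the element.* Put $e_0=1$, and define projections in $A_s$ by
$$p_s=0\oplus\big(e_{s-1}(x_{s-1})\otimes1_{\lambda_{s,1}}\big),\qquad e_s=\phi_s(e_{s-1})-p_s.$$
In $A$, the $p_s$ are pairwise orthogonal and $1-e_s=p_1+\dots+p_s$. Also $\tau(p_s)\le R_{s-1}/R_s=2^{-s-1}$. Put $a=\sum_{s\ge1}2^{-s}p_s$. Then
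$$d_\tau(a)=\sum_s\tau(p_s)\le\tfrac12.$$

*Step 3: for every $k\ge1$, $k[a]\not\le(k-1)[1]$.* Suppose otherwise. Then $k[1-e_k]\le(k-1)[1]$. This is a subequivalence of projections, so it holds over $A_T$ for some $T\ge k$.

For $t\ge k$, let $\eta_t\subseteq\xi_t$ be the range bundle of the image of $e_k$ in $A_t$. Put
$$g_t=k\eta_t-\xi_t=(k-1)\xi_t-k(\xi_t-\eta_t)\in K^0(X_t),\qquad\rho_t=\operatorname{rank}g_t.$$
By the subequivalence, $g_T$ is the class of a vector bundle. For $t>k$, the form of $\phi_t$ gives
$$g_t=g_{t-1}+\rho_{t-1}\zeta_t,\qquad\rho_t=(m_t+1)\rho_{t-1}.$$
Since $\rho_T\ge0$, we get $0\le\rho_t\le(k-1)R_t$ for all $t\ge k$.

We show by induction on $t\ge k$ that $c_j(g_t)\ne0$ for some $j>\rho_t$. At $t=T$ this is a contradiction, because the Chern classes of a vector bundle vanish above its rank.

For $t=k$, restrict to the copy of $\mathbb{CP}^{N_k}$ given by the first factor of $Y_k$, with all other coordinates fixed. There $\eta_k$ is trivial, and $\xi_k$ is the sum of a trivial bundle and $R_{k-1}$ copies of $\lambda_{k,1}$. So the total Chern class of $g_k$ restricts to $(1+h_{k,1})^{-R_{k-1}}$. The coefficient of $h_{k,1}^{N_k}$ in this class is nonzero, and $N_k=kR_k>\rho_k$.

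Now let $t>k$, and suppose $c_j(g_{t-1})\ne0$ with $j>\rho_{t-1}$. We have
$$c(g_t)=c(g_{t-1})\prod_{\nu=1}^{m_t}(1+h_{t,\nu})^{\rho_{t-1}}.$$
Since $\rho_{t-1}\le N_t$, the class $\prod_\nu h_{t,\nu}^{\rho_{t-1}}$ is nonzero. All cohomology groups involved are free. So $c_{j+m_t\rho_{t-1}}(g_t)$ has the nonzero Künneth component
$$c_j(g_{t-1})\otimes\prod_\nu h_{t,\nu}^{\rho_{t-1}}\in H^{2j}(X_{t-1})\otimes H^{2m_t\rho_{t-1}}(Y_t).$$
Since $j+m_t\rho_{t-1}>\rho_t$, the induction is complete.

*Step 4: the dimension function.* Write $u=[1]$, so that $[a]\le u$. Suppose $d(a)<1$ for all $d\in DF(A)$. By (C5) there are $N\ge1$ and $y\in W(A)$ with
$$N[a]+u+y\le Nu+y.$$
Iterating gives $M(N[a]+u)+y\le MNu+y$ for all $M\ge1$. Choose $L$ with $y\le Lu$. Then
$$M(N+1)[a]\le(MN+L)u.$$
For $M=L+1$ this contradicts Step 3. Hence $d(a)=1$ for some $d\in DF(A)$. ∎

**Remark 6.2 (the comparison theorems of [PP]).** Theorems 3.6–3.8 of [PP] establish "weak strict comparison" for certain unital algebras with the ideal property, finitely many extremal quasitraces and almost unperforated $W(A)$. Almost unperforation and the existence of a quasitrace $\tau$ already suffice, as a direct consequence of a result of Rørdam.

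Indeed, suppose $a,b$ satisfy the hypothesis of [PP, Definition 3.1]. Then $d_\tau(b)>0$, and $f([a])<1$ for every additive, order-preserving $f:W(A)\to[0,\infty]$ with $f([b])=1$. One such $f$ equals $d_\tau/d_\tau(b)$ on the classes dominated by a multiple of $[b]$, and equals $\infty$ elsewhere. So $[a]\le N[b]$ for some $N$. In an almost unperforated semigroup, this inequality and the strict inequalities $f([a])<1$ imply $[a]\le[b]$ [R3, Proposition 3.2].
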